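# Scaling limit of non-bipartite maps with large faces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that non-bipartite Boltzmann planar maps with large faces converge to the stable carpets and gaskets of Curien, Miermont and Riera, whose theorem covers the bipartite case. For maps with a long boundary we obtain convergence to a stable disk. The proof adapts, for the disk, the passage through a random perimeter of Albenque, Holden and Sun for triangulations of polygons, and rests on a new maximal inequality for labels. As a consequence, critical percolation clusters of Boltzmann triangulations converge to the stable gasket of index $7/6$, as conjectured by Bernardi, Curien and Miermont, and critical Ising clusters converge to the stable carpet of index $11/6$.

## 1. Introduction

Random planar maps with small faces converge after rescaling to the Brownian sphere. This was proved by Le Gall [LG] and Miermont [Mi13], and extended to regular critical non-bipartite Boltzmann maps by Addario-Berry and Albenque [ABA]. With a boundary the limit is the Brownian disk, as shown by Bettinelli and Miermont [BM] for bipartite maps and by Albenque, Holden and Sun [AHS] for triangulations of polygons.

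Other limits appear when face degrees are heavy-tailed. Le Gall and Miermont [LGM] obtained subsequential limits of Hausdorff dimension $2\alpha$, with $\alpha\in(1,2)$; see also Marzouk [Ma]. Curien, Miermont and Riera [CMR] proved that the limit is unique. It is a random space $\mathcal S_\alpha$, called the stable gasket for $\alpha<3/2$ and the stable carpet for $\alpha\ge3/2$. All three papers concern bipartite maps.

This restriction excludes the clusters of spin models on triangulations, which contain odd cycles. In particular it leaves out the conjecture of Bernardi, Curien and Miermont [BCM] that critical percolation clusters converge to the stable map of index $7/6$. In this paper we remove the restriction and prove the conjecture (see Section 1.3).

### 1.1. Main results

A map is *rooted* if it has a distinguished corner, and *pointed* if it has a distinguished vertex. Given nonnegative numbers $\mathbf q=(q_k)_{k\ge1}$, the weight of a planar map $m$ is $w(m)=\prod_f q_{\deg f}$, where the product is over faces. We call $\mathbf q$ *admissible* if rooted pointed maps have finite total weight. Let $F_k$ be the total weight of rooted maps whose root face has degree $k$, the root face being given weight $1$.

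Throughout, $\mathbf q$ is admissible, $q_k>0$ for some odd $k$ and for some $k\ge3$, and
$$F_k\sim C_{\mathbf q}\,\gamma^k k^{-\alpha-1/2}\qquad(k\to\infty)\tag{1.1}$$
for some $\alpha\in(1,2)$ and $C_{\mathbf q},\gamma>0$. The constants $v,\mathsf s>0$ below are given in (3.2).

**Theorem 1.1.** *Let $M_n$ be a rooted map with $n$ vertices, chosen with probability proportional to $w$. Give length $v^{-1/2}(\mathsf sn)^{-1/(2\alpha)}$ to each edge and mass $1/n$ to each vertex. As $n\to\infty$ through the values for which it is defined, $M_n$ converges in law to $\mathcal S_\alpha$ in the Gromov–Hausdorff–Prokhorov (GHP) topology.*

**Theorem 1.2.** *Let $M^{(k)}$ be a rooted map with root face of degree $k$, chosen with probability proportional to the weight of its other faces. Give length $(vk)^{-1/2}$ to each edge and mass $\mathsf sk^{-\alpha}$ to each vertex. As $k\to\infty$, $M^{(k)}$ converges in law in the GHP topology to the free stable disk $\mathcal D_\alpha$.*

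Both limits are defined in Section 2.3.

The plan of the proof resembles that of [AHS]. We encode the map by a labeled forest and prove convergence of the coding processes, treating the bridge around a macroscopic face separately from the trees attached to it. We then bound distances from above by merging paths, and conclude by Le Gall's re-rooting argument [LG].

The main difficulty is the convergence of labels. In the bipartite case, label increments are centered given the tree, and Kolmogorov's criterion applies. This centering fails here. The symmetrization of [ABA] shuffles the children of every vertex, whereas the stable limit remembers their order around large faces. We use only the mirror symmetry of the encoding. We sort faces into dyadic classes of degree and prove a maximal inequality for each class, which does not involve the planar order (Section 4.2).

Theorem 1.2 has a second difficulty: re-rooting requires an identity in law for the disk, while [CMR] supplies it for $\mathcal S_\alpha$. We borrow the key idea of [AHS], which is to treat a *random* perimeter first. In our setting the random perimeter is the degree of a large face of $M_n$ (Section 7).

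### 1.2. Universality

Assumption (1.1) is the usual way to define the stable universality class. It requires no pointwise asymptotics for $q_k$, and criticality follows from it (Lemma 3.2). We do not reprove the uniqueness theorem of [CMR], which enters through Theorem 2.1.

### 1.3. Application to percolation and Ising clusters on triangulations

Sample a rooted triangulation of the sphere, with loops and multiple edges allowed, with probability proportional to $(12\sqrt3)^{-\#\text{vertices}}$. Perform site percolation with parameter $1/2$, or bond percolation with parameter $(2\sqrt3-1)/11$, and condition the root edge to be open. By [BCM], the root cluster has law proportional to $w$ for an admissible $\mathbf q$ with $q_3>0$ and $F_k\sim C\gamma^kk^{-5/3}$.

Next, weight spin configurations on triangulations by $\nu^{\#\text{monochromatic edges}}t^{\#\text{edges}}$, with $\nu=1+1/\sqrt7$ and $t$ the radius of convergence, and condition the root edge to be monochromatic. Albenque and Ménard [AM] show that the root spin cluster has the same description, with $F_k\sim C\gamma^kk^{-7/3}$. Theorem 1.1 therefore gives the following.

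**Corollary 1.3.** *Condition each of these clusters to have $n$ vertices, and equip it with its own graph distance and the uniform probability measure. With distances multiplied by $n^{-3/7}$, the percolation clusters converge in law in the GHP topology to constant multiples of $\mathcal S_{7/6}$. With distances multiplied by $n^{-3/11}$, the Ising cluster converges to a constant multiple of $\mathcal S_{11/6}$.*

By [LGM, CMR], these limits have dimensions $7/3$ and $11/3$, and the second is homeomorphic to the Sierpiński carpet.

## 2. Preliminaries

### 2.1. Basic notation

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ depending only on $\mathbf q$ and on parameters that have been fixed. We write $a\asymp b$ if also $b\lesssim a$, and $a\sim b$ if $a/b\to1$. The vertex set of a map $M$ is $V(M)$, and its graph distance is $d$. Convergence of processes on intervals of varying length includes convergence of the lengths.

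### 2.2. Trees

List the vertices of a plane tree $T$ in lexicographic order as $u_0,\dots,u_{|T|-1}$, and let $\xi_i$ be the number of children of $u_i$. The *Łukasiewicz path* is $W_i=\sum_{j<i}(\xi_j-1)$. For $j<i$, set
$$m(j,i)=W_{j+1}-\min_{j+1\le r\le i}W_r+1.\tag{2.1}$$
Then $u_j$ is an ancestor of $u_i$ if and only if $m(j,i)\le\xi_j$. In that case $u_i$ lies in the subtree of the $m(j,i)$-th child of $u_j$.

Suppose that $T$ is a Galton–Watson tree whose offspring generating function satisfies $g(y)-y\sim A(1-y)^\alpha$ as $y\uparrow1$. Then $\mathbb E\xi=1$ and $\mathbb P(\xi>x)\sim cx^{-\alpha}$ [BGT, Theorem 8.1.6]. Extend $W$ to an infinite random walk. The process $W_{\lfloor Nt\rfloor}/(AN)^{1/\alpha}$ converges to the stable process with no negative jumps and $\mathbb Ee^{-zX_t}=e^{tz^\alpha}$. Its Lévy measure is denoted by $\Pi$. We use four standard facts, for those $N$ with $\mathbb P(|T|=N)>0$.

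* **(T1)** $\mathbb P(|T|=N)\asymp N^{-1-1/\alpha}$, by the cycle lemma and the local limit theorem.
* **(T2)** The height of $T$ exceeds $h$ with probability $O(h^{-1/(\alpha-1)})$ [Sl]. Given $|T|=N$, the height is $o(N)$ in probability [Du].
* **(T3)** Uniformly in $j\ge1$, the walk first hits $-j$ at time $r$ with probability $O(1/r)$. Indeed, this probability is $\frac jr\mathbb P(W_r=-j)$. Split the walk into two halves, one of which must be at most $-j/2$. The bounds $\mathbb E|W_r|\lesssim r^{1/\alpha}$ and $\sup_i\mathbb P(W_r=i)\lesssim r^{-1/\alpha}$ then give $\mathbb P(W_r=-j)\lesssim1/j$.
* **(T4)** Given $|T|=N$, the path is the cyclic shift, at its first minimum, of the *bridge* obtained by conditioning on $W_N=-1$. For fixed $\varepsilon>0$, the first $\lfloor(1-\varepsilon)N\rfloor$ steps of the bridge have a bounded density with respect to independent steps. This density is uniformly close to a continuous function of the rescaled endpoint.

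### 2.3. Stable carpets, gaskets and disks

We consider two processes $X$ on an interval $[0,\mathcal A]$, with the convention $X_{0-}=0$.

* In the *sphere case*, $X$ is the normalized excursion of the stable process and $\mathcal A=1$.
* In the *disk case*, $X$ is the stable process started from $1$ and stopped at its hitting time $\mathcal A$ of $0$. Here $\mathbb Ee^{-z\mathcal A}=e^{-z^{1/\alpha}}$, so $\mathbb E\mathcal A^{-1}=\Gamma(1+\alpha)$.

Attach an independent standard Brownian bridge $\beta_s$ to each jump $\Delta_s=X_s-X_{s-}$, including the jump at time $0$ in the disk case. Following [LGM], set
$$Z_t=\sum_{s\le t}\sqrt{\Delta_s}\;\beta_s\Big(\frac{X_s-\inf_{[s,t]}X}{\Delta_s}\wedge1\Big).\tag{2.2}$$
For each $t$ the series converges in $L^2$ given $X$, and $Z$ has a continuous version. Let $Z^\delta$ be the finite sum over the jumps larger than $\delta$.

View $[0,\mathcal A]$ as a circle, and put
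$$\mathfrak z(s,t)=Z_s+Z_t-2\max\{\min\nolimits_{[s,t]}Z,\ \min\nolimits_{[t,s]}Z\}.$$
For $0<s<t<\mathcal A$, write $s\approx t$ and $t\approx s$ if $X_{s-}=X_t=\inf_{[s,t]}X$. These are the identifications of the looptree coded by $X$ [CK], except for the pair $(0,\mathcal A)$, on which $\mathfrak z$ vanishes. Define
$$D^*(s,t)=\inf\sum_{i=1}^r\mathfrak z(s_i,t_i),$$
where $r\ge1$, $s_1=s$, $t_r=t$, and $t_i=s_{i+1}$ or $t_i\approx s_{i+1}$ for $i<r$.

Equip $[0,\mathcal A]/\{D^*=0\}$ with $D^*$ and the image of Lebesgue measure. In the sphere case this space is $\mathcal S_\alpha$, up to the choice of normalization. In the disk case we reweight its law by $\mathcal A^{-1}/\Gamma(1+\alpha)$ and call the result the *free stable disk* $\mathcal D_\alpha$.

Below, $U$ and $U'$ are conditionally independent uniform points of $[0,\mathcal A]$.

**Theorem 2.1** ([CMR]). *In the sphere case, $D^*(U,U')$ has the same law as $Z_U-\min Z$.*

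Indeed, the main result of [CMR] identifies $D^*$ with the limit of the graph distance in bipartite maps, jointly with $(X,Z)$, and in those maps the distinguished vertex is uniform.

The following path properties hold almost surely in both cases (see [Ko, Proposition 2.10]).

* **(P1)** If $s$ is a jump time, $X$ takes values below $X_s$ immediately after $s$. If also $s>0$, it takes values below $X_{s-}$ immediately before $s$.
* **(P2)** If $s\approx t$ and $s<t$, then $X_{r-}>X_t$ for all $r\in(s,t)$, and $X$ takes values below $X_t$ immediately after $t$.

Property (P2) follows from (P1) and two facts: local minima are distinct, and the excursion above the level of a local minimum begins with a jump from strictly below that level.

## 3. Bijection for maps with arbitrary face degrees

### 3.1. The Bouttier–Di Francesco–Guitter bijection

A *mobile* is a plane tree whose vertices are *white vertices*, *flags* and *faces*. Every edge joins a face to a white vertex or a flag, and flags have degree two. Each face $f$ carries a closed path with steps in $\{1,0,-1\}$, whose length is denoted by $\deg f$. In cyclic order, the neighbors of $f$ correspond to its down steps (white vertices) and its flat steps (flags).

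Each white vertex has a label $\ell$, equal to the starting height of all its down steps. The two flat steps of a flag have the same height. Heights are defined up to a global shift. Between consecutive white corners of the contour, the label decreases by at most one.

**Theorem 3.1** ([BDG]). *Pointed maps $(M,v^*)$ are in bijection with mobiles, in such a way that:*

1. *faces correspond to faces of the same degree, and white vertices to $V(M)\setminus\{v^*\}$;*
2. *$d(x,v^*)=\ell(x)-\min\ell+1$ for every white vertex $x$;*
3. *flags correspond to the edges whose endpoints are equidistant from $v^*$, and white corners to the other edges;*
4. *the edge of a white corner joins it to the next white corner with smaller label, or to $v^*$ if there is none.*

Give mobiles the weight $w$ and an extra weight $u\in(0,1]$ per white vertex. Let $R(u)$ be the total weight of mobiles rooted at a white corner, including the single vertex. Let $S(u)$ be the total weight of half-mobiles hanging from a flag. By admissibility $R=R(1)$ and $S=S(1)$ are finite, and $S>0$ because some odd degree is allowed.

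Decomposing at the root face shows that pointed maps with root face of degree $k$ have total weight
$$F_k^\bullet(u)=[z^0]\big(z+S(u)+R(u)/z\big)^k.\qquad\text{Hence}\qquad F_k=\int_0^1F_k^\bullet(u)\,du.\tag{3.1}$$
Write $F^\bullet_k=F_k^\bullet(1)$, and set
$$c=S+2\sqrt R,\qquad v=\frac{2\sqrt R}{c},\qquad\mathsf s=\frac{\sqrt{2\pi v}\,C_{\mathbf q}}{\Gamma(1+\alpha)}.\tag{3.2}$$

### 3.2. Sampling the mobile

We grow a mobile from a white root, as in [Mi06]. A white vertex has $j\ge0$ child faces with probability $R^{-1}(1-R^{-1})^j$, and a flag has one child face. After removing the step of its parent, a face of degree $k$ is a path of $k-1$ steps. Its total increment is $1$ if the parent is white and $0$ if the parent is a flag. We choose this path with probability proportional to $q_kR^{\#\text{down}}S^{\#\text{flat}}$.

The normalizing constants are $1-R^{-1}$ and $S$, by decomposition at the root. Each finite mobile therefore has probability $w/R$, and the mobile is almost surely finite. Given $k$, the path is a conditioned random walk with step probabilities $(\sqrt R,S,\sqrt R)/c$, whose variance is $v$.

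White vertices and flags form an irreducible two-type branching process which dies out. Its mean matrix is thus finite with spectral radius at most $1$, and its diagonal entries are strictly smaller than $1$. In particular, *the flags descending from a flag through flags only form a subcritical process*.

The *gadget* of a white vertex or flag consists of its descendants, stopped at the first white vertices. These white vertices are its *children*, taken in contour order. As in [Mi08], the white vertices form a Galton–Watson tree $T$, with independent gadgets. Let $\xi$ be the number of children in a white gadget, and let $\mu<\infty$ be the mean number of children in a flag gadget. Put
$$\kappa=(\sqrt R+S\mu)/c.$$
This is the mean number of children contributed by one step of the unconditioned walk.

The *displacement* across a face, towards one of its offspring, is the mid-height of the offspring's step minus the mid-height of the parent's step. For a set $I$ of degrees, let $Y^I_m$ be the sum of the displacements across faces with degree in $I$, on the way to the $m$-th child of a gadget. Let $L^I(x)$ be the same sum on the way from the root to a white vertex $x$. We omit $I$ when all degrees are allowed, so that $L$ is the label up to a constant.

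The *mirror image* of a mobile is obtained by reversing the order of the faces at each white vertex and of the steps in each face. This preserves the law and changes the sign of every displacement.

We work in two settings, each with a scale $\lambda\to\infty$ and with $N=\lambda^\alpha/\mathsf s$.

* **Sphere case.** We condition on $|T|=n-1$ and choose $\lambda$ so that $N=n-1$. Let $\mathbb P_n^+$ be the law of the resulting pointed map, with its root forgotten.
* **Disk case.** We take $\lambda=k$. We start from a root face carrying a closed walk of $k$ steps, with the step probabilities above, and grow independent subtrees from its neighbors. This gives $M^{(k)}$ reweighted by its number of vertices, with a uniform distinguished vertex. We regard the root face and the gadgets of its flags as the gadget of a fictitious root $u_0$ of $T$. When measuring distances we replace $u_0$ by $u_1$.

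### 3.3. The offspring distribution

**Lemma 3.2.** *We have $\gamma=c$, and the generating function of $\xi$ satisfies $g(y)-y\sim\mathsf s\kappa^\alpha(1-y)^\alpha$ as $y\uparrow1$.*

*Proof.* We apply Laplace's method to (3.1), as is done in [BCM]. Let $c(u)=S(u)+2\sqrt{R(u)}$ and $\varphi(u)=\log(c/c(u))$. The function $\varphi$ is continuous and strictly decreasing, with $\varphi(1)=0$. The local limit theorem holds uniformly for $u$ near $1$, and gives
$$F_k\sim c^k(2\pi vk)^{-1/2}\int_0^1e^{-k\varphi(u)}\,du.$$
The integral decays subexponentially, so $\gamma=c$. By (1.1) and Karamata's Tauberian theorem, $1-u\sim\mathsf s\,\varphi(u)^\alpha$.

Put $y=R(u)/R=\mathbb Eu^{|T|}$. Then $S(u)/S$ is the generating function, evaluated at $y$, of the number of children of a flag. Hence
$$c-c(u)\sim(S\mu+\sqrt R)(1-y),\qquad\text{that is,}\qquad\varphi(u)\sim\kappa(1-y).$$
Finally $y=ug(y)$, so $g(y)-y=(1-u)g(y)\sim\mathsf s\kappa^\alpha(1-y)^\alpha$. ∎

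Section 2.2 therefore applies to $T$, with $(AN)^{1/\alpha}=\kappa\lambda$.

**Lemma 3.3.** *The total variation distance between $\mathbb P_n^+$ and the law of $M_n$, unrooted and uniformly pointed, tends to $0$.*

*Proof.* Let $E_1\ge N$ be the number of white corners and $E_0$ the number of flags. By Theorem 3.1, the density of the second law with respect to the first is proportional to $1+E_0/E_1$. Up to an additive constant, $E_0$ and $E_1$ are sums over the gadgets of integrable variables. By (T4), each half of the bridge has a bounded density with respect to independent gadgets. Hence $E_0/N$ and $E_1/N$ converge in $L^1$ to constants, and so does $E_0/E_1$. ∎

## 4. Convergence of the Łukasiewicz and label processes

For $0\le t<|T|/N$, set
$$X^{(\lambda)}_t=\frac{W_{\lfloor Nt\rfloor+1}}{\kappa\lambda},\qquad Z^{(\lambda)}_t=\frac{L(u_{\lfloor Nt\rfloor})}{\sqrt{v\lambda}}.$$
This section is devoted to the following result.

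**Proposition 4.1.** *In both cases, $(X^{(\lambda)},Z^{(\lambda)})$ converges in law to $(X,Z)$, for the Skorokhod topology in the first coordinate and the uniform topology in the second.*

### 4.1. Large faces

Let $\Lambda$ be the largest face degree in a white gadget, and let $\pi(I)$ be the expected number of its faces with degree in $I$. The degree of a face has one of two laws, according to the type of its parent. The measure $\pi$ is a combination of these two laws with finite positive coefficients.

**Lemma 4.2.**

1. *We have $\pi((x,\infty))\lesssim x^{-\alpha}$.*
2. *The symmetric difference of $\{\Lambda>x\}$ and $\{\xi>\kappa x\}$ has probability $o(x^{-\alpha})$.*
3. *Fix $\delta>0$ and let $y(t)=Y^{(\delta\lambda,\infty)}_{\lceil\xi t\rceil}/\sqrt{v\lambda}$ for $t\in(0,1]$. The measures $N\,\mathbb P\big(\Lambda>\delta\lambda,\ (\xi/(\kappa\lambda),y)\in\cdot\big)$ converge weakly to the distribution of $(\Delta,\sqrt\Delta\,\beta)$, where $\Delta$ is distributed according to $\mathbf 1_{\Delta>\delta}\Pi(d\Delta)$ and $\beta$ is an independent Brownian bridge.*
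4. *Fix $\eta>0$. With probability $1-o(\lambda^{-\alpha})$, no corner of the root of the gadget has more than $\eta\lambda$ children both before and after it.*

*Proof.* Consider a face of degree $k\to\infty$. By the law of large numbers, the number of children descending from its first $\lfloor tk\rfloor$ steps is $\kappa tk+o(k)$, uniformly in $t$, in probability. Its path divided by $\sqrt{vk}$ converges to a Brownian bridge. A face of either type occurs at a prescribed place of the gadget with positive probability. Hence $\pi((x,\infty))\lesssim\mathbb P(\xi>\kappa x/2)$, which proves (1).

Now sum over the faces $f$ of the gadget with $\deg f>\delta x$. By the branching property, for each type of $f$ the following are independent: the face $f$ with its descendants, and the rest of the gadget. The rest is almost surely finite, and its law does not depend on $x$. By (1), degrees above $Kx$ contribute $O(K^{-\alpha}x^{-\alpha})$ to the sum. For $\deg f\le Kx$, the descendants of $f$ contain another face of degree larger than $\delta x$ with probability $O(x^{1-\alpha})$.

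We let $x\to\infty$ and then $K\to\infty$. On $\{\Lambda>\delta x\}$, outside an event of probability $o(x^{-\alpha})$, we obtain that:

* there is exactly one face of degree larger than $\delta x$;
* all but $o(x)$ children descend from it;
* $\xi=(\kappa+o(1))\Lambda$.

Moreover, the displacements across this face, indexed by the rank of the child divided by $\xi$, are asymptotically $\sqrt{v\Lambda}$ times an independent Brownian bridge.

To treat gadgets without a large face, classify pairs of children by their last common face. Pairs with no common face contribute a constant, so
$$\mathbb E[\xi^2;\Lambda\le\delta x]\lesssim1+\sum_{k\le\delta x}k^2\pi(\{k\})\lesssim(\delta x)^{2-\alpha}.$$
Thus $\mathbb P(\xi>\kappa x,\Lambda\le\delta x)\lesssim\delta^{2-\alpha}x^{-\alpha}$, with a constant independent of $\delta$. Letting $\delta\to0$ and using the regular tail of $\xi$ gives (2).

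Item (3) follows, since $N\mathbb P(\xi>\kappa\lambda\Delta)\to\Pi((\Delta,\infty))$. In (4), the excluded event forces $\xi>\eta\lambda$. By (2), up to probability $o(\lambda^{-\alpha})$, all but $o(\lambda)$ children then descend from a single face, and so lie on the same side of every corner. ∎

### 4.2. Small faces

**Lemma 4.3.** *For the unconditioned tree $T$ and every $\varepsilon>0$,*
$$\lim_{\delta\to0}\limsup_{\lambda\to\infty}\ \lambda\,\mathbb P\Big(\max_{z\in T}\big|L^{[1,\delta\lambda]}(z)\big|>\varepsilon\sqrt\lambda\Big)=0.$$

*Proof.* Fix $I=(x/2,x]$ with $1\le x\le\lambda$, and fix $p\ge2$.

*One gadget.* For a face $f$, let $|f|\ge1$ be its depth in the gadget, counted in faces. Let $M_f$ be the largest absolute displacement across $f$. Since $\sum_h h^{-p/(p-1)}<\infty$, Hölder's inequality gives
$$|Y_m^I|^p\lesssim\sum_{f}|f|^pM_f^p,$$
where the sum is over the faces on the way to the $m$-th child that have degree in $I$.

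The maximum of a random walk bridge satisfies $\mathbb E[M_f^p\mid\deg f]\lesssim(\deg f)^{p/2}$. Given the path of $f$, the mean number of children descending from $f$ is $O(\deg f)$. By subcriticality, the mean number of faces at depth $h$ decays geometrically. With Lemma 4.2(1), we get
$$\mathbb E\max_m|Y_m^I|^p\lesssim x^{p/2-\alpha},\qquad\mathbb E\sum_m|Y_m^I|^p\lesssim x^{p/2+1-\alpha}.\tag{4.1}$$
The same bounds hold for a flag gadget.

*One ancestral line.* The measure $\mathbb E\sum_m\delta_{Y^I_m}$ has mass $\mathbb E\xi=1$, and it is symmetric by the mirror symmetry. Let $(\Sigma_h)$ be the random walk with this step law. Writing $|z|$ for the generation of $z$, the branching property gives
$$\mathbb E\sum_{|z|=h}|L^I(z)|^p=\mathbb E|\Sigma_h|^p.$$
Fix $K\ge1$ and let $H=K\lambda^{\alpha-1}$. For $h\le H$, Rosenthal's inequality and (4.1) yield
$$\mathbb E|\Sigma_h|^p\lesssim(hx^{2-\alpha})^{p/2}+hx^{p/2+1-\alpha}\lesssim x^{p/2}(\lambda/x)^{(\alpha-1)p/2}.$$

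*The whole tree.* Call a vertex *active* if its gadget has a face with degree in $I$. This has probability $O(x^{-\alpha})$, independently of the value of $L^I$ at that vertex. For any $z$, either $L^I(z)=0$, or $L^I(z)$ is the value of $L^I$ at the last active strict ancestor of $z$ plus one of the $Y^I_m$ of that ancestor. It therefore suffices to sum over active vertices:
$$\mathbb E\max_{|z|\le H}|L^I(z)|^p\lesssim H\Big(x^{-\alpha}\max_{h\le H}\mathbb E|\Sigma_h|^p+x^{p/2-\alpha}\Big)\lesssim\lambda^{p/2-1}(x/\lambda)^{\theta p},$$
where $\theta=(2-\alpha)/2-\alpha/p$.

Choose $p$ so that $\theta>0$, and apply Minkowski's inequality over $x=2^{-j}\delta\lambda$, $j\ge0$. Markov's inequality and (T2) then bound the quantity inside the limits by
$$C_K\,\varepsilon^{-p}\delta^{\theta p}+CK^{-1/(\alpha-1)}.$$
Let $\delta\to0$ and then $K\to\infty$. ∎

### 4.3. Proof of Proposition 4.1

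*Step 1: large faces.* Fix $\delta\in(0,1)$. Mark each step of $W$ whose gadget has $\Lambda>\delta\lambda$ with the function $y$ of Lemma 4.2(3). For independent gadgets, that lemma and the Poisson approximation show that the rescaled walk and its marks converge jointly. The limit is the stable process, with each jump $\Delta_s>\delta$ marked by $\sqrt{\Delta_s}\beta_s$.

In the disk case, the root face supplies the initial jump and its bridge, by the first paragraph of the proof of Lemma 4.2. The gadgets of its flags contain a face of degree larger than $\delta\lambda$ with probability $O(\lambda^{1-\alpha})$. Stopping the walk when it hits $-1$ gives convergence to the marked process $X$.

In the sphere case, (T4) transfers the convergence to the first $\lfloor(1-\varepsilon)N\rfloor$ steps of the bridge. By exchangeability, the remaining steps carry no mark and have small rescaled oscillation, with probability tending to $1$ as $\varepsilon\to0$. So the marked bridge converges. The stable bridge attains its minimum at a unique time, which is not a jump time, and shifting at that time produces the normalized excursion [Ch]. We again obtain convergence to the marked process $X$.

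By (2.1), a marked step $j$ contributes $y_j(m(j,i)/\xi_j)$ to the rescaled label of $u_i$ if $i>j$ and $m(j,i)\le\xi_j$. Otherwise it contributes $0$. Running infima of $X$ are continuous, and the bridges vanish at both ends. These finitely many contributions therefore converge uniformly to the corresponding terms of (2.2). Hence the rescaled process $L^{(\delta\lambda,\infty)}$ converges to $Z^\delta$, jointly with $X^{(\lambda)}$.

*Step 2: small faces.* We claim that in both cases
$$\lim_{\delta\to0}\limsup_{\lambda\to\infty}\mathbb P\big(\max|L^{[1,\delta\lambda]}|>\varepsilon\sqrt\lambda\big)=0.\tag{4.2}$$

In the disk case, the fictitious root has $O(\lambda)$ children with high probability. Lemma 4.3 and a union bound control their subtrees. By (4.1), the gadgets of the at most $k$ flags of the root face contribute $O(\lambda^{1/2-(\alpha-1)/p})$ in $L^p$, for $p>2\alpha$.

In the sphere case, let $r=\lfloor3N/4\rfloor$. Let $B$ be the event that $|T|>r$ and $|L^{[1,\delta\lambda]}(u_i)|>\varepsilon\sqrt\lambda$ for some $i\le r$. This event depends only on the first $r$ gadgets. By the Markov property, (T3) and (T1),
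$$\mathbb P(B\mid|T|=N)\lesssim\frac{\mathbb P(B)\,N^{-1}}{N^{-1-1/\alpha}}\lesssim\lambda\,\mathbb P(B).$$
Lemma 4.3 thus controls the vertices of index at most $r$. In the mirror image, $u_i$ has index at most $N-i+|u_i|$. By (T2), with high probability every vertex has index at most $r$ in $T$ or in its mirror image. This proves (4.2).

*Step 3.* By Step 1, applied jointly for two values of $\delta$, and by (4.2), the family $(Z^\delta)$ is Cauchy in probability for the uniform norm. Its limit is $Z$. Since $L=L^{(\delta\lambda,\infty)}+L^{[1,\delta\lambda]}$, the proposition follows. ∎

## 5. Labels and distances

### 5.1. The distance between two points

For white corners $e,e'$, put
$$\zeta(e,e')=\ell(e)+\ell(e')-2\max\{\min\nolimits_{[e,e']}\ell,\ \min\nolimits_{[e',e]}\ell\}+2,$$
where the minima are over the white corners of the two contour intervals. Follow the edges of Theorem 3.1(4) from $e$ and from $e'$. The two paths have merged by the time they are one level below the minimum of either interval. So if $e$ and $e'$ are corners of $x$ and $x'$, then
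$$d(x,x')\le\zeta(e,e').\tag{5.1}$$

The *time* of a white corner is $\tau(e)=i/N$, where $u_i$ is the last vertex whose first corner has been visited when the contour reaches $e$. Let $G$ be the largest number of corners with the same time.

**Lemma 5.1.** *In both cases, $G=O(\log\lambda)$ with probability tending to $1$.*

*Proof.* Explore the unconditioned mobile in contour order. The number of faces at a white vertex is geometric. Hence at each white corner, with probability $p_0>0$ independently of the past, the vertex has one more face with a white descendant. In that case the next white corner is the first corner of a new vertex. The number of corners with a given time therefore has an exponential tail. A union bound concludes, using (T1) in the sphere case. ∎

In the next lemma we use Skorokhod's representation. We assume that the convergence in Proposition 4.1 and the convergence $G/\sqrt\lambda\to0$ hold almost surely.

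In the disk case, Lemma 4.2(4) and a union bound let us assume one more property. Uniformly over all white corners, the smaller of the numbers of children of the vertex before and after the corner is $o(\lambda)$.

**Lemma 5.2.** *Almost surely, the following hold.*

1. *Uniformly in $e$ and $e'$, we have $\zeta(e,e')/\sqrt{v\lambda}-\mathfrak z(\tau(e),\tau(e'))\to0$.*
2. *If $s\approx t$, there are pairs of corners of a common vertex whose times converge to $s$ and $t$.*
3. *In the disk case, if pairs of corners of a common vertex have times converging to $s$ and $t$ along a subsequence, then $D^*(s,t)=0$.*

*Proof.* (1) Labels decrease by at most one from a white corner to the next. A corner with time $i/N$ thus has label between $\ell(u_i)-G$ and $\ell(u_{i+1})+G$, with indices taken cyclically. The claim follows from the uniform convergence to $Z$, which is continuous on the circle.

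(2) Let $s<t$ and let $\varepsilon>0$ be small. By (P2), there is $\eta>0$ such that $X\ge X_t+2\eta$ on $[s+\varepsilon,t-\varepsilon]$ and $\inf_{[t,t+\varepsilon]}X<X_t-2\eta$. Let $i$ be the last index before $N(t-\varepsilon)$ with $W_i\le\kappa\lambda(X_t+\eta)$.

Since $X_{s-}=X_t$, for large $\lambda$ we have $|i/N-s|\le2\varepsilon$ and $W_i\ge\kappa\lambda(X_t-\eta)$. The first $j>i$ with $W_j<W_i$ then satisfies $|j/N-t|\le2\varepsilon$. The first and last corners of $u_i$ have times $i/N$ and $(j-1)/N$. Let $\varepsilon\to0$ slowly.

(3) By the triangle inequality, we may assume that one of the corners is the first corner of a vertex $u_i$, with $i/N\to s<t$. Suppose that the other corner has $m$ children of $u_i$ before it. Its time is $(j-1)/N$, where $j$ is the first index after $i$ with $W_j=W_{i+1}-m$.

As $\min(m,\xi_i-m)=o(\lambda)$, the value $W_j$ is within $o(\lambda)$ of $W_i$ or of $W_{i+1}$. Along a subsequence, $W_j/(\kappa\lambda)$ therefore converges to some $h\in\{X_{s-},X_s\}$. Moreover $X\ge h$ on $(s,t)$, and $X_{t-}=h$. By (P1), $t$ is not a jump time and $h=X_{s-}$. Thus $s\approx t$ or $(s,t)=(0,\mathcal A)$. ∎

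### 5.2. The re-rooting argument

Let $D^{(\lambda)}(s,t)=d(u_{\lfloor Ns\rfloor},u_{\lfloor Nt\rfloor})/\sqrt{v\lambda}$.

**Proposition 5.3.** *In either case, suppose that $D^*(U,U')$ is stochastically dominated by $Z_U-\min Z$. Then $(X^{(\lambda)},Z^{(\lambda)},D^{(\lambda)})$ converges in law to $(X,Z,D^*)$. The map, with distances divided by $\sqrt{v\lambda}$ and mass $1/N$ per vertex, converges in law in the GHP topology to $[0,\mathcal A]/\{D^*=0\}$.*

*Proof.* By (5.1) and Lemma 5.2(1), $D^{(\lambda)}$ is tight, and every subsequential limit $D$ is a continuous pseudo-metric with $D\le\mathfrak z$. By Lemma 5.2(1) and (2), $D(s,t)=0$ whenever $s\approx t$. Hence $D\le D^*$.

Given the map, the vertex $v^*$ is uniform. In the sphere case this holds up to a vanishing error, by Lemma 3.3. The distance between two uniform vertices thus has asymptotically the same law as the distance from a uniform vertex to $v^*$. By Theorem 3.1(2),
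$$D(U,U')\overset{d}{=}Z_U-\min Z.\tag{5.2}$$
Together with $D\le D^*$ and the hypothesis, this forces $D(U,U')=D^*(U,U')$ almost surely. By continuity, $D=D^*$.

Finally, match $u_{\lfloor Nt\rfloor}$ with the class of $t$, and match $v^*$ as one of its neighbors. This correspondence has vanishing distortion, and Lebesgue measure couples the two measures up to a vanishing mass. This gives the GHP convergence. ∎

## 6. Convergence of maps without boundary

*Proof of Theorem 1.1.* Theorem 2.1 is the hypothesis of Proposition 5.3 in the sphere case. Since $\lambda\sim(\mathsf sn)^{1/\alpha}$, the result follows from that proposition and Lemma 3.3. ∎

We record a consequence that does not refer to the root. For white vertices $x,x'$, let $d_r(x,x')$ be the minimum of $\sum_{i=1}^{r'}\zeta(e_i,e_i')$ over $r'\le r$ and over all corners such that:

* $e_1$ is a corner of $x$ and $e'_{r'}$ is a corner of $x'$;
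* $e_i'$ and $e_{i+1}$ are corners of a common vertex for each $i<r'$.

The function $d_r$ depends only on the unrooted pointed map.

**Corollary 6.1.** *Let $x,x'$ be independent uniform white vertices. For every $\varepsilon>0$,*
$$\lim_{r\to\infty}\limsup_{n\to\infty}\mathbb P_n^+\big(d_r(x,x')>d(x,x')+\varepsilon n^{1/(2\alpha)}\big)=0.$$

*Proof.* Take a coupling in which the convergence of Proposition 5.3 is almost sure, and let $x,x'$ correspond to $U,U'$. Choose a finite chain that nearly attains $D^*(U,U')$. By Lemma 5.2(1) and (2), it is the limit of discrete chains with the same number of steps and asymptotically the same rescaled cost. Since the rescaled distance $d(x,x')$ converges to $D^*(U,U')$, the result follows. ∎

## 7. Convergence of maps with a boundary

To apply Proposition 5.3 in the disk case, we need the following statement.

**Proposition 7.1.** *In the disk case, $D^*(U,U')$ is stochastically dominated by $Z_U-\min Z$.*

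This concerns only the limiting object, so we may prove it using any perimeters that tend to infinity.

### 7.1. Maps with a random perimeter

*Proof of Proposition 7.1.* For large $K$, choose $k\in(K,2K]$ with probability $q_kF_k^\bullet/\mathcal Z_K$, where $\mathcal Z_K$ is the normalizing constant. Given $k$, sample the pointed map of the disk case. Call the resulting law $\mathbb Q_K$.

By the local limit theorem, $\pi(\{k\})\lesssim q_kc^kk^{-1/2}\lesssim q_kF_k^\bullet$. Lemma 4.2(2) therefore gives
$$\mathcal Z_K\gtrsim\mathbb P(K<\Lambda\le2K)\gtrsim K^{-\alpha}.$$

Let $B_J$ be the event that the number of vertices lies in $[K^\alpha/J,JK^\alpha]$ and that at most $J$ faces have degree larger than $K$. By Proposition 4.1 and Lemma 4.2(1),
$$\lim_{J\to\infty}\liminf_{K\to\infty}\mathbb Q_K(B_J)=1.$$

Consider an unrooted pointed map $m\in B_J$ with $n$ vertices. Under $\mathbb Q_K$, each rooting in a face of degree in $(K,2K]$ has probability $w(m)/\mathcal Z_K$, and there are at most $2KJ$ corners in such faces. Under $\mathbb P_n^+$, each rooting at a white corner has probability $w(m)/(R\,\mathbb P(|T|=n-1))$, and there are at least $n-1$ white corners. Automorphisms divide both counts by the same factor. Using (T1),
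$$\mathbb Q_K(m)\le\frac{2KJ\,R\,\mathbb P(|T|=n-1)}{(n-1)\,\mathcal Z_K}\,\mathbb P_n^+(m)\le C_JK^{-\alpha}\,\mathbb P_n^+(m).$$
There are at most $JK^\alpha$ possible values of $n$. Summing over them and applying Corollary 6.1, we obtain for every $\varepsilon>0$
$$\lim_{r\to\infty}\limsup_{K\to\infty}\mathbb Q_K\big(d_r(x,x')>d(x,x')+\varepsilon\sqrt{vk}\big)=0.\tag{7.1}$$

Now rescale with $\lambda=k$. Under $\mathbb Q_K$, the coding processes still converge to the pair $(X,Z)$ of the disk case. Fix $r$, and pass to a subsequence along which these processes converge jointly with $d(x,x')/\sqrt{vk}$, with $d_r(x,x')/\sqrt{vk}$, and with the times of $x$ and $x'$. Call the last four limits $\Theta$, $\Theta_r$, $U$ and $U'$, and use Skorokhod's representation.

Take discrete chains attaining $d_r(x,x')$, and extract a subsequence along which the times of their corners converge. Lemma 5.2(1) and (3) give $D^*(U,U')\le\Theta_r$. The argument for (5.2) shows that $\Theta$ has the law of $Z_U-\min Z$. Hence, for all $t$,
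$$\mathbb P\big(D^*(U,U')>t+\varepsilon\big)\le\mathbb P(Z_U-\min Z>t)+\mathbb P(\Theta_r>\Theta+\varepsilon).$$
By (7.1), the last term tends to $0$ as $r\to\infty$. Letting $\varepsilon\to0$ completes the proof. ∎

### 7.2. Maps with a prescribed perimeter

*Proof of Theorem 1.2.* By Propositions 7.1 and 5.3, the pointed map of the disk case converges, along all integers $k$, to $[0,\mathcal A]/\{D^*=0\}$. The law of $M^{(k)}$ is obtained from it by reweighting by $N/|V(M)|$, where $N=k^\alpha/\mathsf s$.

This weight converges in law to $\mathcal A^{-1}$, jointly with the space. By (1.1), (3.2) and the local limit theorem, its expectation is
$$\frac{k^\alpha}{\mathsf s}\,\frac{F_k}{F_k^\bullet}\longrightarrow\frac{\sqrt{2\pi v}\,C_{\mathbf q}}{\mathsf s}=\Gamma(1+\alpha)=\mathbb E\mathcal A^{-1}.$$
The weights are therefore uniformly integrable, and the reweighted laws converge to the law of $\mathcal D_\alpha$. ∎
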